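\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{TheoremA}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Warning}[Lemma]{Warning}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}

\title[The pre-exponential factor in three dimensions]{The pre-exponential factor of the hopping conductivity in three-dimensional random resistor networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

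\begin{document}
\maketitle

\begin{abstract}
We consider the resistor network on $\Z^3$ with i.i.d.\ conductances $e^{-\zeta X_e}$, the usual lattice version of the Miller--Abrahams network. As $\zeta\to\infty$, the exponential order of its conductivity is that of the critical conductance $g_c$. We prove that, up to multiplicative constants, the conductivity equals $g_c/\xi$, where $\xi$ is the correlation length of bond percolation at $p_c-1/\zeta$. This is the formula predicted by Shklovskii and Efros and by Le Doussal. It follows from two-sided bounds valid for every law of the conductances. As a second application we obtain Straley's non-universal conductivity law for percolation with sufficiently heavy-tailed resistances. We use two recent results as black boxes: Feng's path inequality and the critical estimates of Guo, Li and Zeng.
\end{abstract}

\section{Introduction}
We study random resistor networks on $\Z^3$ whose i.i.d.\ conductances are spread over many orders of magnitude. The main example is $c_e=e^{-\zeta X_e}$ with $\zeta$ large. It models the Miller--Abrahams (MA) network \cite{MA} of a doped semiconductor, where $\zeta$ grows as the temperature or the density of impurities decreases.

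Ambegaokar, Halperin and Langer \cite{AHL} argued that the conductivity $\sigma$ is governed by the \emph{critical conductance} $g_c$, the threshold at which the edges with $c_e\geq g_c$ start to percolate. On the logarithmic scale this is now a theorem. For lattice networks see \cite{GK}. For the MA network on a Poisson point process it is Mott's law, derived by Faggionato \cite{F} from the bounds on left-right crossings of Faggionato and Mimun \cite{FM}. These bounds were extended to energy marks of both signs in \cite{FH}. All these arguments work at a fixed distance from the percolation threshold, and so they do not determine the ratio $\sigma/g_c$.

The physical theory goes further. According to Shklovskii and Efros \cite[Ch.~5]{SE}, the current flows in a network of mesh $\xi$, the correlation length at distance $1/\zeta$ from the threshold, and each link of this network has conductance of order $g_c$. In dimension three this gives
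\begin{equation}\label{law}
\sigma\asymp g_c/\xi\approx g_c\,\zeta^{-\nu},
\end{equation}
where $\nu$ is the correlation length exponent. The value of the exponent in \eqref{law} was debated for a long time. Le Doussal \cite{LD} argued that it is $(d-2)\nu$ for $d\leq 6$, and Ty\v{c} and Halperin \cite{TH} gave bounds. We know of no earlier proof of \eqref{law}.

Our main result (Theorem \ref{teo1}) bounds the conductivity of any i.i.d.\ network on $\Z^3$ from both sides in terms of $\xi$. The bounds match at strong disorder and give $\sigma\asymp g_c/\xi$ (Corollary \ref{cor1}). They also give the non-universal exponent $t=\nu+1/\mu$ for percolation with resistances of small tail index $\mu$ (Corollary \ref{cor2}), predicted in \cite{S,HFS,MGM}. We do not assume that $\nu$ exists.

Let us describe the proof. As in \cite{CC,FM,F}, we bound the conductivity from below through disjoint left-right crossings, but now inside the critical window. The difficulty is that a link of length $\xi$ might contain many resistances of order $1/g_c$ in series, and a cut of area $\xi^2$ might contain many conductances of order $g_c$ in parallel. We modify crossings and cuts until all their edges satisfy a two-arm event that involves two values of the percolation parameter. We then show that a box of side $\xi$ contains, on average, a bounded number of such edges in the window.

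This requires a three-dimensional version of part of Kesten's near-critical theory \cite{K,N}, and several ideas are borrowed. Separation of arms is from \cite{K}. Arms with defects and important edges appear in the plane in \cite{DSV,GPS}. The tortuosity argument is that of Aizenman and Burchard \cite{AB}. Turning pivotal boxes into pivotal edges follows Aizenman and Grimmett \cite{AG}, and our use of decision trees follows \cite{DRT}. Steering by quarter faces is from \cite{GM}. Planarity is replaced by Feng's path inequality \cite{Fe}, which grew out of the work of Kozma and Nitzan \cite{KN}. Combining that inequality with second moments along a path is also done in \cite{Fe}.

Our results concern the lattice. We do not treat the MA network on a Poisson point process, for which we know no analogue of input (I2) below.

\section{Model and main results}\label{model}
Let $(U_e)$ be i.i.d.\ uniform variables on $(0,1)$, indexed by the edges of $\Z^3$. Given a non-increasing function $g:(0,1)\to[0,\infty)$, the edge $e$ has conductance $c_e:=g(U_e)$. Every law on $[0,\infty)$ arises in this way.

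\begin{Definition}[Conductivity]
Let $\Lambda_N:=\{0,\dots,N\}^3$. Let $\cC_N$ be the minimum of $\sum_{\{x,y\}\subset\Lambda_N}c_{\{x,y\}}(\varphi(x)-\varphi(y))^2$ over all $\varphi$ equal to $0$ on $\{x_1=0\}$ and to $1$ on $\{x_1=N\}$. We set $\sigma_-:=\liminf_N\cC_N/N$ and $\sigma_+:=\limsup_N\cC_N/N$.
\end{Definition}

An edge is \emph{$p$-open} if $U_e\leq p$. We write $\P_p$ for the resulting bond percolation and $p_c$ for its threshold. We write $|x|$ for the sup norm, $B_r(x)$ for the box of radius $r$ around $x$, $\partial B_r(x)$ for its outermost layer, and $B_r:=B_r(0)$. We set
\[
\pi_p(r):=\P_p(0\lr\partial B_r),\qquad q_p(r,R):=\P_p(B_r\lr\partial B_R),
\]
and we drop the index when $p=p_c$. For $0<\e<p_c$ the \emph{correlation length} $\xi_\e$ is defined by $1/\xi_\e=-\lim_n n^{-1}\log\pi_{p_c-\e}(n)$.

\begin{TheoremA}\label{teo1}
There are constants $C,\kappa,\e_1>0$ such that, for every non-increasing $g$ and every $\e\in(0,\e_1]$, almost surely
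\begin{equation}\label{main}
\frac{1}{C\,\xi_\e\,\cR_\e}\leq\sigma_-\leq\sigma_+\leq\frac{C\,\cG_\e}{\xi_\e},
\end{equation}
where
\[
\cG_\e:=g(p_c-\e)+\sum_j2^{\kappa j}g(p_c+2^j\e),\qquad
\cR_\e:=\frac1{g(p_c+\e)}+\sum_j\frac{2^{\kappa j}}{g(p_c-2^j\e)}.
\]
The sums run over the $j\geq0$ for which the argument of $g$ lies in $(0,1)$.
\end{TheoremA}

Below, $u\asymp v$ means that $u/v$ stays between two positive constants.

\begin{Corollary}\label{cor1}
Let $c_e=e^{-\zeta X_e}$, where the $X_e$ are i.i.d.\ with distribution function $F$. Suppose that $F(x_c)=p_c$ and that $F$ has a positive derivative at $x_c$. Then, for $\zeta$ large, almost surely
\[
\sigma_\pm\asymp e^{-\zeta x_c}/\xi_{1/\zeta},
\]
with constants depending only on $F$.
\end{Corollary}

\begin{Corollary}\label{cor2}
Let $0<\mu<1/\kappa$. Suppose that $c_e=0$ with probability $1-p$, and that $\P(c_e\leq t\mid c_e>0)=t^\mu$ for $t\in[0,1]$. Then, for $p-p_c>0$ small, almost surely
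\[
\sigma_\pm\asymp(p-p_c)^{1/\mu}/\xi_{p-p_c},
\]
with constants depending only on $\mu$.
\end{Corollary}

The proof also shows that $c\e^{-1/3}\leq\xi_\e\leq C\e^{-C}$. So the factor $1/\xi_{1/\zeta}$ lies between two negative powers of $\zeta$. If $\xi_\e=\e^{-\nu+o(1)}$, the exponents in the two corollaries are $\nu$ and $\nu+1/\mu$.

\medskip

Besides classical tools (the Harris and BK inequalities and Russo's formula \cite{G}, and the results of \cite{LSS,OSSS}), we use the following two theorems.

\smallskip

{\bf (I1)} (Feng \cite[Theorem 2]{Fe}). \emph{Consider independent bond percolation on a finite graph, with parallel edges allowed. Let $o$ be a vertex, and let $A\not\ni o$ and $T$ be vertex sets with $\P(o\lr A)>0$. Then}
\[
\P(o\nlr T\mid o\lr A)\leq\max_\gamma\P(\gamma\nlr T)^{1/3},
\]
\emph{where $\gamma$ ranges over the vertex sets of the self-avoiding paths from $o$ to $A$.}

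\smallskip

{\bf (I2)} (Guo, Li and Zeng \cite{GLZ}). \emph{For critical bond percolation on $\Z^3$ there are $c,C,K_0>0$ such that, for $1\leq r\leq R$ and $x\neq0$,}
\[
c\,\frac{\pi(R)}{\pi(r)}\leq q(r,R)\leq C\,\frac{\pi(R)}{\pi(r)},\qquad
\P_{p_c}\bigl(0\lr x\text{ in }B_{K_0|x|}\bigr)\geq c\,\pi(|x|)^2 .
\]

\begin{Remark}
Both results are recent preprints. The proof in \cite{GLZ} relies on an annulus estimate from a companion paper, announced there as in preparation. Our results depend on that work through the two displayed statements in (I2), and in no other way.
\end{Remark}

\subsection{Outline of the paper}
In Section \ref{reduction} we reduce Theorem \ref{teo1} to a statement on near-critical percolation, Theorem \ref{teo2}. Section \ref{gluing} contains the gluing tools, and Section \ref{critical} shows that they apply at $p_c$. Section \ref{twoarm} treats two-arm events. Theorem \ref{teo2} is proved in Section \ref{window} and the corollaries in Section \ref{corollaries}. Two technical proofs are postponed to Sections \ref{proofratio} and \ref{proofFS}.

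\begin{Warning}
The constants $c,C$ may change from line to line, and $u\lesssim v$ means $u\leq Cv$. We omit integer parts. The parameter $p$ of $\P_p$ always stays in a fixed compact subinterval of $(0,1)$. Hence estimates at bounded scales hold after adjusting the constants, and we do not comment on them.
\end{Warning}

\section{Reduction to near-critical percolation}\label{reduction}
For an edge $f=\{x,x+e_i\}$ we set $B_r(f):=B_r(x)$ and $|f|:=\max(|x|,1)$.

\begin{Definition}[Important edge]
The edge $f$ is \emph{$(\e,r)$-important} if the following holds in the graph $B_r(f)$ with $f$ deleted. There are two $(p_c+\e)$-open paths to $\partial B_r(f)$, one from each endpoint of $f$, and no $(p_c-\e)$-open path, possibly of length zero, joins them. For $r<2$ every edge is declared important.
\end{Definition}

This event is independent of $U_f$ and decreases in $r$. The definition gives at once the following \emph{rerouting property}. Let $\gamma$ be a self-avoiding $(p_c+\e)$-open path through $f$, with both ends outside $B_r(f)$. If $f$ is not $(\e,r)$-important, then $f$ can be removed from $\gamma$ by inserting a $(p_c-\e)$-open path of $B_r(f)$ and erasing loops.

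\begin{Definition}[Good site]\label{defgood}
Fix $p$, an integer $R$, and a deterministic subset of $\Z^3$ whose points we call \emph{marks}. A mark $x$ is \emph{active} if $x\lr\partial B_R(x)$. A site $z\in20R\,\Z^3$ is \emph{good} if:
\begin{itemize}
\item $B_{4R}(z)$ contains an active mark;
\item for each of the six neighbours $z'$ of $z$ in $20R\,\Z^3$, every active mark of $B_{4R}(z)$ is connected in $B_{100R}(z)$ to a mark of $B_{4R}(z')$.
\end{itemize}
\end{Definition}

The marks reached in the second condition are themselves active. So every path of good sites is accompanied, within distance $100R$, by an open path.

\begin{TheoremA}\label{teo2}
There are a function $L:(0,2]\to\{1,2,\dots\}$ and constants $a,c_*,\e_0>0$ with the following properties.
\begin{itemize}
\item[(a)] $(\e'/\e)^{1/3}\lesssim L(\e)/L(\e')\lesssim(\e'/\e)^{1/a}$ for $\e\leq\e'\leq2$.
\item[(b)] For $\e\leq\e_0$, an edge is $(\e,c_*L(\e))$-important with probability at most $C\e^{-1}L(\e)^{-3}$.
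\item[(c)] Given $\delta>0$, for every large $M$ and then all small $\e$, we have $q_{p_c-\e}(R,2R)\leq\delta$ with $R=ML(\e)$.
\item[(d)] Given $\delta>0$, for all small $\e$ there are $R\asymp L(\e)$ and a set of marks such that, at $p=p_c+\e$, each site is good with probability at least $1-\delta$. The constants depend on $\delta$.
\item[(e)] $\xi_\e\asymp L(\e)$ for small $\e$.
\end{itemize}
\end{TheoremA}

We will use several times the following form of the Peierls argument.

\begin{Lemma}\label{peierls}
Given $\ell\geq1$ there are $\delta,c>0$ with the following property. Suppose that each site of $\Z^3$ is bad with probability at most $\delta$, and that sets of sites at distance larger than $\ell$ are independent. Then, with probability at least $1-Ce^{-n}$, every sequence of sites from the origin to distance $n$ with jumps at most $\ell$ visits at least $cn$ distinct sites that are not bad.
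\end{Lemma}
\begin{proof}
Such a sequence contains a self-avoiding one with $m=\lceil n/\ell\rceil$ sites. There are at most $C^m$ of these, and half of the sites of a given one are bad with probability at most $2^m\delta^{cm}$.
\end{proof}

\begin{Proposition}
Theorem \ref{teo2} implies Theorem \ref{teo1}.
\end{Proposition}
\begin{proof}
Fix $\e$ small and put $L:=L(\e)$ and $\kappa:=3/a$. Let $\e_j:=2^j\e$, for $j$ up to the first index with $\e_j\geq1$. Put $r_j:=c_*L(\e_j)$ if $\e_j\leq\e_0$, and $r_j:=0$ otherwise. By (a), $r_j\lesssim2^{-j/3}L$ and there are $O(\log L)$ indices. Hence
\begin{equation}\label{sumr}
\textstyle\sum_j(r_j+2)\lesssim L .
\end{equation}
Call $f$ \emph{$j$-relevant} if $|U_f-p_c|\leq\e_j$ and $f$ is $(\e_j,r_j)$-important. By (b) and (a), this has probability at most $CL(\e_j)^{-3}\lesssim2^{\kappa j}L^{-3}$. By the ergodic theorem, a.s.\ for $N$ large and all $j$,
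\begin{equation}\label{count}
\#\{j\text{-relevant edges of }\Lambda_N\}\lesssim2^{\kappa j}(N/L)^3 .
\end{equation}

\emph{Lower bound.} Take $R$ as in (d) with $\delta$ small. By \cite{LSS}, the good sites dominate a highly supercritical site percolation. Consider the box $[-N,2N]\times[N/4,3N/4]^2$. By the standard bound on disjoint crossings \cite[Thm.~7.68 and Lemma 11.22]{G} and Borel--Cantelli, a.s.\ for $N$ large it has $n\geq c(N/L)^2$ vertex-disjoint left-right crossings by good sites. Each of them is accompanied by a $(p_c+\e)$-open path.

Define the \emph{depth} of a $(p_c+\e)$-open edge $f$ as the least $j$ with $U_f>p_c-\e_j$. We modify each path in stages $j=0,1,\dots$. At stage $j$ we use the rerouting property to remove, one at a time, the edges $f$ of depth $j$ that are not $j$-relevant and for which $B_{r_j}(f)$ contains no end of the path. Each removal inserts only edges of larger depth. So stage $j$ terminates, and it moves the path by at most $r_j+1$.

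By \eqref{sumr}, the final path is within distance $CL$ of the coarse crossing. It therefore contains a left-right crossing of $\Lambda_N$, and each edge lies on a bounded number of these $n$ crossings. On them, every edge of depth $j$ is $j$-relevant. Its conductance is at least $g(p_c+\e)$ if $j=0$, and at least $g(p_c-\e_{j-1})$ if $j\geq1$.

Send a unit flow along each crossing. By \eqref{count} the total flow has energy at most $C(N/L)^3\cR_\e$. Thomson's principle gives
\[
\cC_N\gtrsim n^2(L/N)^3/\cR_\e\gtrsim N/(L\cR_\e).
\]

\emph{Upper bound.} We build a partition of $\Lambda':=[-N,2N]^3$ into \emph{pieces}, starting from the $(p_c-\e)$-clusters of $\Lambda'$. At stage $j=0,1,\dots$ put $t_j:=2r_j+4$, and join two pieces if a $(p_c+\e_j)$-open edge links them. Treat each component of this graph of pieces as follows.

If the union of the component has diameter less than $t_j$, merge it into one piece. Otherwise fix a rooted spanning tree. Choose a piece $v$, as far from the root as possible, whose remaining subtree has a union of diameter at least $t_j$. Cut off this union as a new piece, and repeat while such a $v$ exists. If something remains, it has diameter less than $t_j$ and is adjacent to one of the chosen pieces $v$. Add it to the new piece of that $v$.

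After stage $j$ we have:
\begin{itemize}
\item each piece is connected by $(p_c+\e_j)$-open edges;
\item each piece lies within distance $t_j$ of one of the old pieces that it contains;
\item if a $(p_c+\e_j)$-open edge links two distinct pieces, both have diameter at least $t_j$.
\end{itemize}
By \eqref{sumr}, each final piece lies within distance $CL$ of a $(p_c-\e)$-cluster that it contains. We call this cluster its \emph{core}.

Let $f\subset\Lambda_N$ link two distinct final pieces, so that $U_f>p_c-\e$. Let $j$ be the least index with $U_f\leq p_c+\e_j$. After stage $j$ the endpoints of $f$ were in distinct pieces of diameter at least $t_j$. These pieces are unions of $(p_c-\e)$-clusters, so $f$ is $j$-relevant. Moreover $c_f\leq g(p_c-\e)$ if $j=0$, and $c_f\leq g(p_c+\e_{j-1})$ if $j\geq1$. By \eqref{count}, the total conductance of all such edges is at most $C(N/L)^3\cG_\e$.

Take $R=ML$ as in (c), with $\delta$ small and $M$ so large that the cores of adjacent pieces are within distance $R$. Consider walks that move either along $(p_c-\e)$-open edges or by \emph{jumps} of length at most $R$. Let $\Phi(v)$ be the least number of jumps in such a walk from the left face of $\Lambda_N$ to $v$.

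Call $x\in R\,\Z^3$ bad if $B_R(x)\lr\partial B_{2R}(x)$ at level $p_c-\e$. A long walk that visits $B_R(x)$, with $x$ not bad, has a jump with an endpoint in $B_{2R}(x)$. By Lemma \ref{peierls} and Borel--Cantelli, a.s.\ for $N$ large we have $\Phi\geq cN/L$ on the right face.

Let $\varphi(v)$ be the value of $\Phi$ on the core of the piece of $v$. Then $\varphi\leq1$ on the left face and $\varphi\geq cN/L-1$ on the right face. Also $\varphi$ is constant on pieces and changes by at most $1$ along each edge. Truncating and normalizing $\varphi$, we get
\[
\cC_N\lesssim(L/N)^2(N/L)^3\cG_\e=N\cG_\e/L .
\]
By (e), the two bounds give \eqref{main}.
\end{proof}

\section{Gluing: preliminary tools}\label{gluing}
Contract a set $S$ to one vertex in (I1), and use $1-(1-x)^{1/3}\geq x/3$. On every finite graph we obtain
\begin{align}
\P(S\nlr T)&\leq\P(S\nlr A)+\max_\gamma\P(S\cup\gamma\nlr T)^{1/3},\label{F1}\\
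\P(S\lr T)&\geq\tfrac13\,\P(S\lr A)\min_\gamma\P(S\cup\gamma\lr T),\label{F2}
\end{align}
where $\gamma$ ranges over the paths from $S$ to $A$.

For a box $Q=B_r(x)$ we write $\lambda Q:=B_{\lambda r}(x)$. A \emph{curve at $Q$} is a deterministic connected subset of $2Q$ of diameter at least $r$. Every path that joins $Q$ to the complement of $2Q$ contains one.

\begin{Definition}[Regularity]
The parameter $p$ is \emph{regular up to scale $L$}, with constants $c_0>0$ and $K\geq10$, if the following hold for $1\leq r\leq L$.
\begin{itemize}
\item[(B)] $q_p(r,2r)\leq1-c_0$.
\item[(C)] Let $Q$ have radius $r$, and let $Q'$ meet $Q$ and have radius in $[r/2,2r]$. Then any curve at $Q$ is connected in $KQ$ to any curve at $Q'$ with $\P_p$-probability at least $c_0$.
\end{itemize}
\end{Definition}

Property (B) has two consequences. By independence, there is $\alpha\in(0,1)$ with
\begin{equation}\label{decay}
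q_p(s,t)\lesssim(s/t)^\alpha\qquad(1\leq s\leq t\leq L).
\end{equation}
By covering with small boxes and Harris' inequality, for each fixed $\lambda$,
\begin{equation}\label{block}
\P_p(\text{no open path in $B_{\lambda r}$ has diameter at least }r)\geq c(\lambda)\qquad(r\leq L).
\end{equation}

A \emph{corridor} is a sequence of boxes $Q_1,\dots,Q_n$ in which consecutive boxes meet and have radii within a factor $2$.

\begin{Lemma}\label{corridor}
Assume (C) up to scale $L$. Let $Q_1,\dots,Q_n$ be a corridor with radii at most $L$, and consider percolation on a finite graph containing all edges of the boxes $KQ_i$. Let $\gamma,\gamma'$ be curves at $Q_1,Q_n$, and let $S,T$ be sets with $S\cap2Q_1=T\cap2Q_n=\emptyset$. Then
\begin{gather*}
\P_p(\gamma\lr\gamma')\geq c^n,\qquad\P_p(\gamma\lr T)\geq c^n\,\P_p(T\lr Q_n),\\
\P_p(S\lr T)\geq c^n\,\P_p(S\lr Q_1)\,\P_p(T\lr Q_n).
\end{gather*}
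\end{Lemma}
\begin{proof}
Let $u_i$ be the least probability that $\gamma$ is connected to a given curve at $Q_i$. Then $u_1\geq c_0$. Fix $s\in\gamma$. One of the faces of $Q_i$, call it $A$, is at distance at least the radius of $Q_i$ from $s$. So the union of $\gamma$ with any path from $\gamma$ to $A$ contains a curve at $Q_i$. By \eqref{F2} and (C), $u_{i+1}\geq c_0u_i/3$. This gives the first bound. The second follows from \eqref{F2} with source $T$ and $A=Q_n$. The third follows from \eqref{F2} with source $S$ and $A=Q_1$.
\end{proof}

By \eqref{block} and Lemma \ref{corridor}, regularity up to scale $L$ implies regularity up to any fixed multiple of $L$, with other constants. We use this without mention.

\section{Regularity of the critical point}\label{critical}
The first step is a strict improvement of Hammersley's bound $\pi(r)\gtrsim1/r$. It is proved in Section \ref{proofratio}.

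\begin{Proposition}\label{ratio}
There is $\alpha_0>0$ such that $\pi(s)\lesssim(r/s)^{1-\alpha_0}\pi(r)$ for $1\leq s\leq r$. In particular, $\pi(2r)\gtrsim\pi(r)$ and $\sum_{t\leq r}\pi(t)\lesssim r\pi(r)$.
\end{Proposition}

\begin{Lemma}\label{second}
Let $p\leq p_c$. Suppose that $\P_p(0\lr x\text{ in }B_{3K_0|x|})\gtrsim\pi(|x|)^2$ for $1\leq|x|\leq10L$. Then (C) holds up to scale $L$, at $p$ and at every larger parameter.
\end{Lemma}
\begin{proof}
Let $\gamma,\gamma'$ be curves as in (C). Choose $x\in\gamma$ and $y\in\gamma'$ with $|x-y|\geq r/2$. For $1\leq i\leq n:=r/20$ choose $x_i\in\gamma$ and $y_i\in\gamma'$ with $|x_i-x|=|y_i-y|=i$. Let $X$ count the pairs $(i,j)$ with $x_i\lr y_j$ in $KQ$. For $K$ large, $\E_pX\gtrsim n^2\pi(r)^2$.

Let $Y$ count the $x_i$ connected to $\partial B_{r/10}(x)$, and define $Y'$ likewise at $y$. Then $X\leq YY'$, and $Y,Y'$ are independent. If $t=|x_i-x_k|$, then by independence and (I2) both $x_i$ and $x_k$ are counted with probability at most $C\pi(t/3)^2q(2t,r/20)\lesssim\pi(t)\pi(r)$. Since $t\geq|i-k|$, Proposition \ref{ratio} gives $\E_pY^2\lesssim n^2\pi(r)^2$, and the same holds for $Y'$. Hence $\P_p(X>0)\geq(\E_pX)^2/\E_pX^2\geq c$.
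\end{proof}

By (I2), property (C) thus holds at all scales for all $p\geq p_c$. The next statement, proved in Section \ref{proofFS}, is a finite-size criterion.

\begin{Proposition}\label{FS}
For each $\delta>0$ there is $\delta_1>0$ with the following property. Suppose that $p\geq p_c$ and $q_p(r,2r)\geq1-\delta_1$ for some $r\geq1$. Then, for $R=\lfloor r/2\rfloor$ and a suitable set of marks, every site is good with $\P_p$-probability at least $1-\delta$.
\end{Proposition}

\begin{Corollary}
The parameter $p_c$ is regular at all scales.
\end{Corollary}
\begin{proof}
Only (B) remains. If it failed, Proposition \ref{FS} would apply at $p_c$ with $\delta$ as small as we like. Goodness of a site depends on $O(R^3)$ edges. So for some $p<p_c$ all sites would be good with probability at least $1-2\delta$. By \cite{LSS} there would be percolation at $p$, which is absurd.
\end{proof}

\section{Two-arm estimates}\label{twoarm}
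Let $e_0$ be the edge with endpoints $o:=0$ and $o':=e_1$. In Subsections \ref{sub1} and \ref{sub2} this edge is deleted from all graphs.

\subsection{Statement}\label{sub1}
Let $\cA(0,r)$ be the event that $o$ and $o'$ lie in distinct clusters of $B_r$, both meeting $\partial B_r$. For $s\geq1$, let $\cA(s,r)$ be the event that two distinct clusters of the annulus $B_r\setminus B_s$ cross it. We set
\[
\psi_p(r):=\P_p(\cA(0,r)),\qquad\psi_p(s,r):=\P_p(\cA(s,r)),\qquad H_p(r):=r^3\psi_p(r).
\]
Let $D\supset B_L$ be a box or a torus, and let $A,B\subset D\setminus B_L$. Define
\begin{align*}
\cP&:=\{o\lr A,\ o'\lr B,\ A\nlr B\text{ in }D\},\\
\cO(r)&:=\{\text{in }D\setminus B_r:\ A\lr\partial B_{r+1},\ B\lr\partial B_{r+1},\ A\nlr B\}.
\end{align*}
On $\cP$ the edge $e_0$ is pivotal for $\{A\lr B\}$. The event $\cO(r)$ increases in $r$, and it occurs whenever a change of the edges of $B_r$ can affect $\{A\lr B\}$.

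\begin{Proposition}\label{arms}
Let $p$ be regular up to scale $L$, and let $\theta,k>0$. With constants depending only on $c_0,K,\theta,k$, we have:
\begin{itemize}
\item[(i)] $\psi_p(2r)\gtrsim\psi_p(r)$ for $r\leq L$;
\item[(ii)] $\P_p(\cO(r))\lesssim(L/r)^\theta\,\P_p(\cP)/\psi_p(r)+(r/L)^k\,\P_p(\cO(L/2))$ for $r\leq L/2$;
\item[(iii)] $\psi_p(s)\psi_p(s,r)\lesssim(r/s)^\theta\psi_p(r)$ for $2s\leq r\leq L$.
\end{itemize}
\end{Proposition}

\subsection{Proof of Proposition \ref{arms}}\label{sub2}
We drop $p$ from the notation in this subsection. Put $\lambda:=100K$. Let $\delta\in(0,1/10)$ and $\rho\geq\rho_0(\delta):=4\lambda/\delta$.

The \emph{shell} of scale $\rho$ is $B_{3\rho}\setminus B_\rho$. Its two \emph{halves} are $B_{2\rho}\setminus B_\rho$ and $B_{3\rho}\setminus B_{2\rho-1}$. Let $Z$ be a cluster of one half that crosses this half. Its \emph{tip} $u(Z)$ is the lexicographically first point of $Z\cap\partial B_{2\rho}$, and $\hat Z$ is the cluster of the shell that contains $Z$.

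\begin{Definition}[Clean shell]
The shell is \emph{$\delta$-clean} if, for every such $Z$, each open path from $B_{\delta\rho}(u(Z))$ to $\partial B_{\rho/2}(u(Z))$ meets $\hat Z$.
\end{Definition}

By \eqref{block} and BK, the expected number of clusters $Z$ is bounded. Condition on a given set being a cluster of the shell, and on its open edges. This determines the clusters $Z$ inside it and their tips, while the edges not touching it keep their law. Hence, by \eqref{decay},
\begin{equation}\label{clean}
\P(\text{the shell is not $\delta$-clean})\leq\eta(\delta):=C\delta^\alpha .
\end{equation}

Cover $\partial B_{2\rho}$ by $C(\delta)$ boxes of radius $\delta\rho/(4\lambda)$ centred on it. We call them \emph{ports}. For two ports $Q,Q'$ with $\lambda Q\cap\lambda Q'=\emptyset$, define two events.
\begin{itemize}
\item The \emph{inner event}: $o\nlr o'$ in $B_{3\rho}$, $o\lr Q$ in $B_{2\rho}\setminus\lambda Q'$, and $o'\lr Q'$ in $B_{2\rho}\setminus\lambda Q$.
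\item The \emph{outer event}, for $A,B\subset D\setminus B_{3\rho}$: $A\nlr B$ in $D\setminus B_\rho$, $A\lr Q$ in $D\setminus(B_{2\rho-1}\cup\lambda Q')$, and $B\lr Q'$ in $D\setminus(B_{2\rho-1}\cup\lambda Q)$.
\end{itemize}
Let $I_\delta(\rho)$ and $O_\delta(\rho)$ be their largest probabilities over all choices of ports.

Suppose that $\cA(0,3\rho)$ occurs and that the shell is clean. Follow an open path from $o$ until it first hits $\partial B_{2\rho}$. Its last part lies in a crossing cluster $Z$ of the inner half, so $o\lr u:=u(Z)$ in $B_{2\rho}$. The cluster of $o'$ in $B_{3\rho}$ is disjoint from $\hat Z$ and has diameter larger than $\rho$. Since the shell is clean, this cluster avoids $B_{\delta\rho}(u)$. The same holds with $o$ and $o'$ exchanged, for a tip $u'$. So the inner event occurs for ports containing $u$ and $u'$. Since $\cA(0,\rho)$ is independent of the shell,
\begin{equation}\label{iterate}
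\psi(3\rho)\leq C(\delta)I_\delta(\rho)+\eta(\delta)\psi(\rho).
\end{equation}
The same argument in the outer half shows that $\cO(\rho)$ and a clean shell imply an outer event.

\begin{Lemma}\label{junction}
There is $C_0$, independent of $\delta$ and $\delta'$, such that for $10\rho\leq\rho'\lesssim L$ and $A,B\subset D\setminus B_{3\rho'}$,
\[
\P(\cP)\geq c(\delta,\delta')\,(\rho/\rho')^{C_0}I_\delta(\rho)\,O_{\delta'}(\rho').
\]
\end{Lemma}
\begin{proof}
Fix optimal ports $Q_{\rm in},Q'_{\rm in}$ and $Q_{\rm out},Q'_{\rm out}$. Put $S:=\{o\}\cup A$ and $S':=\{o'\}\cup B$. Let $D_1$ be the union of the two disjoint regions allowed to $o$ and to $A$ in the inner and outer events. Let $E_1$ be the event that $o\lr Q_{\rm in}$ and $A\lr Q_{\rm out}$ in $D_1$. Define $D_2$ and $E_2$ likewise for $S'$.

Choose a corridor $(Q_i)$ from $Q_{\rm in}$ to $Q_{\rm out}$ and a corridor $(Q'_j)$ from $Q'_{\rm in}$ to $Q'_{\rm out}$ such that:
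\begin{itemize}
\item the boxes $2KQ_i$ lie in $B_{3\rho'}\setminus B_\rho$ and avoid $D_2$;
\item the boxes $2KQ'_j$ lie in $B_{3\rho'}\setminus B_\rho$ and avoid $D_1$;
\item no box $2KQ_i$ meets a box $2KQ'_j$.
\end{itemize}
To do so, leave the ports radially, move to opposite halves of the first axis, and follow this axis with boxes whose radii are a small fixed fraction of their distance to the origin. This uses $n\leq C(\delta,\delta')+C\log(\rho'/\rho)$ boxes. Also cover $\partial B_{3\rho}$ and $\partial B_{\rho'+1}$ by a bounded number of boxes of radii $\rho/10$ and $\rho'/10$ respectively. We call these the \emph{wall}. Their doubles avoid $D_1$.

To \emph{seal} a box $Q$ means to require that no open path joins $Q$ to $\partial(2Q)$. By (B) and Harris' inequality, $m$ boxes are all sealed with probability at least $c^m$, in any subgraph. We will also use the following fact three times. Given the cluster $W$ of one of the sets $S,S'$ and its open edges, the configuration on the complement of $W$ is an ordinary percolation.

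Let $G_0$ be the disjoint union of the graphs $B_{3\rho}$ and $D\setminus B_{\rho'}$. By independence, the event $E_1\cap E_2\cap\{S\nlr S'\text{ in }G_0\}$ has probability $I_\delta(\rho)O_{\delta'}(\rho')$.

\emph{Step 1.} Condition on the cluster $W$ of $S'$ in $G_0$. In $G_0\setminus W$, seal the wall and the boxes $KQ'_j$. This is independent of $E_1$ and costs a factor $c^n$. The cluster of $S$ in $G_0$ then avoids the wall, so it is also the cluster of $S$ in $D$. Thus, up to a factor $c^n$, we have $E_1$, $E_2$ and $S\nlr S'$ in $D$, and the cluster of $S$ avoids all boxes $KQ'_j$.

\emph{Step 2.} Condition on the cluster $W$ of $S$ in $D$. The conditional probability of $E_2$ is the product of the probabilities of its two connections. Apply Lemma \ref{corridor} in the graph $(D_2\cup\bigcup_jKQ'_j)\setminus W$. It shows that $o'\lr B$ in this graph with probability at least $c^n$ times that product. Independently of this event, seal the boxes $KQ_i$ in $D\setminus W$. Thus, up to another factor $c^n$, we have $E_1$, $o'\lr B$ and $S\nlr S'$, and the cluster of $S'$ avoids all boxes $KQ_i$.

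\emph{Step 3.} Condition on the cluster $W$ of $S'$ in $D$. By Lemma \ref{corridor} in $D\setminus W$, we may replace $E_1$ by $\{o\lr A\}$ at the cost of a last factor $c^n$. The resulting event implies $\cP$.
\end{proof}

\emph{Proof of (i).} Take $D=B_{4\rho'}$, and let $A,B$ be its two faces orthogonal to $e_1$. Join them along the first axis to the ports at $\pm2\rho'e_1$ by Lemma \ref{corridor}, and block a slab around the middle plane by \eqref{block}. These three events are independent, so $O_\delta(\rho')\geq c(\delta)$. Since $\cP\subset\cA(0,4\rho')$, Lemma \ref{junction} gives
\begin{equation}\label{extend}
I_\delta(\rho)\leq C(\delta)(\rho'/\rho)^{C_0}\psi(4\rho')\qquad(\rho'\geq10\rho).
\end{equation}
Taking $\rho=\rho_0$ shows that $\psi(r)\gtrsim r^{-C_0}$. Fix $\delta$ with $3^{C_0}\eta(\delta)\leq1/2$. Iterate \eqref{iterate} over the $m$ scales $3^{-i}\rho$ that are at least $\rho_0$, and use \eqref{extend} with $\rho'=10\rho$. We get
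\[
\psi(3\rho)\leq C\sum_{i<m}2^{-i}\psi(40\rho)+3^{-C_0m}\lesssim\psi(40\rho),
\]
which proves (i). By (i) we can now fix $\delta$ so small that the last term in \eqref{iterate} is at most $\psi(3\rho)/2$. For this $\delta$,
\begin{equation}\label{innersep}
I_\delta(\rho)\gtrsim\psi(\rho).
\end{equation}

\emph{Proof of (ii).} We may assume that $\theta<1$ and that $L/r$ is large. Let $m$ be such that $3^m\asymp(L/r)^{\theta/(2C_0+2)}$. Choose $\delta'$ with $\eta(\delta')^m\lesssim(r/L)^k$; it depends only on $\theta$, $k$ and the regularity constants. Since $\cO(r)$ increases in $r$, we may also assume $r\geq\rho_0(\delta)\vee\rho_0(\delta')$.

The shells of scales $\rho_i:=10\cdot3^ir$, $i<m$, are disjoint and lie in $B_{L/2}$. On $\cO(r)$, either one of them is $\delta'$-clean, or none is and $\cO(L/2)$ occurs. Hence
\[
\P(\cO(r))\leq C\sum_{i<m}O_{\delta'}(\rho_i)+\eta(\delta')^m\,\P(\cO(L/2)).
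\]
By Lemma \ref{junction} and \eqref{innersep}, $O_{\delta'}(\rho_i)\lesssim3^{C_0i}\P(\cP)/\psi(r)$. This proves (ii).

\emph{Proof of (iii).} By (i) we may assume that $r/s$ is large, and $\psi(s)\lesssim(r/s)^C\psi(r)$. Let $\theta'<1/2$, let $3^m\asymp(r/s)^{\theta'}$, and put $r':=3^{-m}r$. Consider the shells of scales $3^{-i}r$, $1\leq i\leq m$. For $\delta'$ small, at least two of them are $\delta'$-clean, except with probability $O((s/r)^k)$.

Suppose that this happens, and let $X\neq Y$ be crossing clusters of $B_r\setminus B_s$. Let $A$ be a port of one clean shell containing a tip in $X$. Let $B$ be a port of another clean shell containing a tip in $Y$. By cleanness, an open path from $A$ to $B$ in $B_r\setminus B_s$ would meet both $X$ and $Y$. So $\cO(s)$ occurs for $D=B_r$ and these $A,B$.

There are $O(m^2)$ choices of $(A,B)$, and for each of them $\P(\cP)\leq\psi(r')\lesssim(r/s)^{C\theta'}\psi(r)$. Applying (ii) at the scales $s$ and $r'$ gives
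\[
\psi(s)\psi(s,r)\lesssim m^2\bigl[(r/s)^{(C+1)\theta'}\psi(r)+(s/r)^{k/2}\psi(s)\bigr].
\]
Take $\theta'$ small and $k$ large. \qed

\subsection{A differential inequality}
Let $p$ and the scale $R$ be such that $q_p(s,t)\leq C_1(s/t)^\alpha$ for $1\leq s\leq t\leq R$, with $\alpha\in(0,1)$. Write
\[
R=Mr,\qquad L=M^\beta r,\qquad\beta:=\alpha/12,
\]
with $r\geq1$, and assume that $p$ is regular up to scale $L$. We work on a torus of side $K_1R$, where $K_1$ is a large fixed constant. Take $x,y$ with $R/2\leq|x-y|\leq4R$, and take $A\subset B_L(x)$ and $B\subset B_L(y)$. Set
\[
\Gamma(p):=\P_p(A\lr B),\qquad w:=\P_p(A\lr\partial B_{2L}(x))\,\P_p(B\lr\partial B_{2L}(y)).
\]

\begin{Proposition}\label{sharp}
For each $k>0$ there is $M_0$, depending only on $k,\alpha,C_1,c_0,K$, such that for $M\geq M_0$
\[
\Gamma'(p)\geq M^{\alpha/2}H_p(r)\bigl(\Gamma(p)-M^{-k}w\bigr).
\]
\end{Proposition}
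\begin{proof}
Group the edges into blocks according to a partition of the torus into cubes of side $r$. Let $\mathrm{Inf}_i$ be the probability that resampling block $i$ changes the indicator of $\{A\lr B\}$. This indicator can be determined by choosing $t$ uniformly in $[R/8,R/4]$ and exploring, block by block, the clusters that meet $\partial B_t(x)$. By the bound on $q_p$, a given block is revealed with probability at most $CM^{-\alpha}$. For $M$ large we have $\Gamma\leq1/2$. The OSSS inequality \cite{OSSS} bounds the variance by the sum of the influences weighted by these probabilities, so
\[
\Gamma/2\leq CM^{-\alpha}\textstyle\sum_i\mathrm{Inf}_i .
\]

There are $O(M^{3\beta})$ blocks within distance $10L$ of $\{x,y\}$, and each has $\mathrm{Inf}_i\leq2\Gamma$. For any other block, $\mathrm{Inf}_i$ is at most the probability of $\cO(3r)$ centred at any edge $e$ of the block. Apply Proposition \ref{arms}(ii) with $\theta=1$ and a large exponent $k'$, and note that $\P_p(\cO(L/2))\leq w$. Averaging over $e$, we get
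\[
\mathrm{Inf}_i\lesssim\frac{M^\beta}{H_p(r)}\sum_{e\in\text{block }i}\P_p(e\text{ is pivotal})+M^{-\beta k'}w .
\]
By Russo's formula,
\[
\Gamma\lesssim M^{3\beta-\alpha}\Gamma+M^{\beta-\alpha}\Gamma'/H_p(r)+M^{3-\beta k'}w .
\]
Take $k'=(k+4)/\beta$ and $M$ large.
\end{proof}

The following bound will be used twice. Let $|x-y|\asymp R$, and let $f$ be an edge at distance $t\lesssim R$ from $\{x,y\}$. Say that $x$ is the closer point. If $t\leq|x-y|/10$, a connection from $x$ to $y$ forces three arms in disjoint regions outside $B_{t/10}(f)$. They go from $x$ to distance $t/2$, from $B_{2t}(x)$ to distance $|x-y|/3$, and from $y$ to distance $|x-y|/3$. If $t>|x-y|/10$, it forces arms of length $cR$ from $x$ and from $y$ outside $B_{t/10}(f)$. In both cases (I2) and Proposition \ref{ratio} give
\begin{equation}\label{outside}
\P_{p_c}(\text{these arms occur})\lesssim\pi(R)^2 .
\end{equation}

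\begin{Corollary}\label{growth}
There is $a>0$ such that, at $p_c$,
\[
(r/R)^3H(R)\leq H(r)\lesssim(r/R)^aH(R)\qquad(1\leq r\leq R).
\]
\end{Corollary}
\begin{proof}
The first inequality holds because $\psi$ is non-increasing. For the second, apply Proposition \ref{sharp} with $A=\{x\}$, $B=\{y\}$ and $k=3$. By (I2), $\Gamma\gtrsim\pi(R)^2$, while $w\leq\pi(r)^2\lesssim M^2\pi(R)^2$. So $\Gamma'\gtrsim M^{a}H(r)\pi(R)^2$ for $M$ large, with $a:=\alpha/2$.

A pivotal edge at distance $t$ from $\{x,y\}$ has two arms to distance $t/10$, and the arms in \eqref{outside} occur. By Russo's formula and Proposition \ref{arms}(i), $\Gamma'\lesssim\Sigma(R)\pi(R)^2$, where $\Sigma(R):=\sum_{2^i\leq R}H(2^i)$. Therefore $H(r)\lesssim(r/R)^a\Sigma(R)$ for all $r\leq R$.

Summing over dyadic $r$ shows that $\Sigma(R/M_1)\leq\Sigma(R)/2$ for some constant $M_1$. Hence $\Sigma(R)\leq2\sum_{R/M_1<2^i\leq R}H(2^i)\lesssim H(R)$.
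\end{proof}

\section{Proof of Theorem \ref{teo2}}\label{window}
Define $L(\e)$ as the least integer $r\geq1$ with $\e H(r)\geq1$. By Corollary \ref{growth} it is finite, $H(L(\e))\asymp1/\e$, and (a) holds. Moreover
\begin{equation}\label{small}
\e H(r)\lesssim c_*^a\qquad(1\leq r\leq c_*L(\e)).
\end{equation}
The constant $c_*$ will be decreased finitely many times. Put $p_\pm:=p_c\pm\e$. A \emph{window edge} is an edge with label in $(p_-,p_+]$, and ``$r$-important'' means $(\e,r)$-important.

\subsection{Proof of (b)}
Let $\cW(0,r)$ be the event that $e_0$ is $r$-important. For $s\geq1$, let $\cW(s,r)$ be the event that $B_r\setminus B_s$ is crossed by two $p_+$-open paths that are not joined by a $p_-$-open path of this annulus. Put $\Pi(s,r):=\P(\cW(s,r))$, with $\Pi(s,r):=1$ if $r\leq8s$. We write $\cA_p$ for the event $\cA$ in the $p$-open configuration.

\begin{Lemma}\label{defect}
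Let $p\in[p_-,p_+]$ and $r>8s$. Let $V$ be $B_{r/2}\setminus B_{2s}$ if $s\geq1$, and $B_{r/2}$ without $e_0$ if $s=0$. On $\cW(s,r)\setminus\cA_p(2s,r/2)$, some window edge $f$ of $V$ is $|f|/10$-important.
\end{Lemma}
\begin{proof}
Suppose that $\cW(s,r)$ occurs and that there is no such $f$. All paths below lie in the graph used to define $\cW(s,r)$. This graph contains $B_{|f|/10}(f)$ for every edge $f$ of $V$ with $|f|\geq20$, and edges with $|f|<20$ are important by convention.

Among the pairs $\gamma,\gamma'$ realizing $\cW(s,r)$, choose one with the fewest window edges in $V$. Rerouting $\gamma$ adds only vertices that are $p_-$-connected to $\gamma$, so it keeps $\gamma$ unconnected to $\gamma'$ at level $p_-$. The same holds for $\gamma'$. By minimality, $\gamma$ and $\gamma'$ have no window edge in $V$. So they contain $p$-open arms across $V$.

Suppose that these arms are $p$-connected in $V$. Then $\gamma$ and $\gamma'$ are joined by a $p_+$-open path all of whose window edges lie in $V$. Choose such a path $\tau$ with the fewest window edges. It has at least one, say $f$. Continue the two parts of $\tau\setminus\{f\}$ along $\gamma$ and $\gamma'$. This gives $p_+$-open paths from the endpoints of $f$ to $\partial B_{|f|/10}(f)$. Since $f$ is not important, a $p_-$-open path joins them. Using it, we can join $\gamma$ to $\gamma'$ without $f$ and without new window edges. This contradicts the choice of $\tau$. Hence $\cA_p(2s,r/2)$ occurs.
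\end{proof}

Suppose that $t\leq|f|<2t$. The label of $f$, the importance of $f$, and the restrictions of $\cW(s,r)$ to $B_{t/2}$ and to the complement of $B_{4t}$ involve disjoint sets of edges. Lemma \ref{defect} therefore gives
\begin{equation}\label{recursion}
\P\bigl(\cW(s,r)\setminus\cA_p(2s,r/2)\bigr)\lesssim\e\sum_tt^3\,\Pi(0,t/10)\,\Pi(s,t/2)\,\Pi(4t,r),
\end{equation}
where $t$ runs over the powers of $2$ with $s\vee1\leq t\leq r/2$.

Put $G(s,r):=(r/s)^{a/2}\psi(r)/\psi(s)$ for $s\geq1$, and $G(0,r):=\psi(r)$. By Proposition \ref{arms} there is $C_2$ such that $\P(\cA_{p_c}(2s,r/2))\leq C_2G(s,r)$ for $r>8s$. Enlarging $C_2$, we also have $C_2G\geq1$ whenever a factor $\Pi$ in \eqref{recursion} equals $1$ by convention. We claim that
\begin{equation}\label{key}
\Pi(s,r)\leq2C_2G(s,r)\qquad(0\leq s\leq r\leq c_*L(\e)).
\end{equation}
We argue by induction on $r$ and, for fixed $r$, by decreasing induction on $s$. The induction hypothesis and Proposition \ref{arms}(i) bound the term $t$ of \eqref{recursion} by
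\[
C\,C_2^3\,\e H(t)\,(r/t)^{a/2}\,G(s,r).
\]
(The factor $(r/t)^{a/2}$ is needed only when $s=0$.) By Corollary \ref{growth} and \eqref{small}, the sum over $t$ is at most $CC_2^3c_*^aG(s,r)$. For $c_*$ small this is at most $C_2G(s,r)$, which proves \eqref{key}. In particular
\begin{equation}\label{key2}
\Pi(0,r)\lesssim\psi(r)\qquad(r\leq c_*L(\e)).
\end{equation}
Since $\psi(c_*L(\e))\asymp\e^{-1}L(\e)^{-3}$, this proves (b), also after later decreases of $c_*$.

\subsection{Stability inside the window}
\begin{Lemma}\label{stable}
For $c_*$ small, every $p\in[p_-,p_+]$ is regular up to scale $c_*L(\e)$, with constants independent of $\e$. Moreover $\psi_p(r)\gtrsim\psi(r)$ for $r\leq c_*L(\e)$.
\end{Lemma}
\begin{proof}
We have $\cA_{p_c}(0,2r)\subset\cW(0,2r)$. So \eqref{recursion} and \eqref{key} give $\psi_p(r)\geq\psi(2r)-Cc_*^a\psi(r)\gtrsim\psi(r)$.

For (B), take a $p_+$-open path from $B_r$ to $\partial B_{2r}$. We can reroute it until it has no window edge meeting $B_{1.8r}\setminus B_{1.2r}$, unless one of those window edges is $r/10$-important. By \eqref{key2}, \eqref{block} and \eqref{small},
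\[
q_{p_+}(r,2r)\leq q(1.2r,1.8r)+C\e H(r)\leq1-c+Cc_*^a .
\]

For (C), let $|x|=r\leq10c_*L(\e)$, and suppose that $0\lr x$ in $B_{K_0r}$ at level $p_c$. We can reroute this path into a $p_-$-open path in $B_{3K_0r}$, unless some window edge of $B_{K_0r}$ is $t/10$-important, where $t$ is its distance from $\{0,x\}$. By \eqref{outside}, \eqref{key2} and Corollary \ref{growth}, this obstruction and the connection occur together with probability at most
\[
C\e\pi(r)^2\sum_{2^i\leq Cr}H(2^i)\lesssim c_*^a\pi(r)^2 .
\]
By (I2), the hypothesis of Lemma \ref{second} holds at $p_-$ for $c_*$ small.
\end{proof}

\subsection{Proof of (c), (d) and (e)}
We apply Proposition \ref{sharp} with
\[
L:=c_*L(\e),\quad r:=M^{-\beta}L,\quad R:=M^{1-\beta}L,\quad A:=B_L(x),\quad B:=B_L(y).
\]
Here $M$ is a large constant, and $\e$ is so small that $r\geq1$. By Lemma \ref{stable}, $H_p(r)\geq M^{-3\beta}H_p(L)\gtrsim M^{-3\beta}/\e$. So, for every $p\in[p_-,p_+]$ that satisfies the assumed bound on $q_p$,
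\begin{equation}\label{ode}
\Gamma'(p)\geq c\,M^{\alpha/4}\e^{-1}\bigl(\Gamma(p)-M^{-k}\bigr).
\end{equation}

For $p\leq p_c$ the bound on $q_p$ holds at all scales by \eqref{decay}. Integrating \eqref{ode} over $[p_-,p_c]$ with $k=7$ gives $\Gamma(p_-)\leq M^{-7}+\exp(-cM^{\alpha/4})$. Cover $B_R$ and $\partial B_{2R}$ by boxes of radius $L$. A union bound over $O(M^6)$ pairs gives $q_{p_-}(R,2R)\lesssim1/M$. This proves (c).

For (d), take $\delta_1$ from Proposition \ref{FS}. It suffices to find $s\in[L,R]$ with $q_{p_+}(s,2s)\geq1-\delta_1$, for some $M$ depending only on $\delta_1$. Suppose that there is none. Together with Lemma \ref{stable}, this gives the bound on $q_p$ for all $p\leq p_+$, with $\alpha$ and $C_1$ depending only on $\delta_1$. A corridor of $O(\log M)$ boxes joins $A$ to $B$, so $\Gamma(p_c)\geq M^{-C_3}$ by Lemma \ref{corridor}. Take $k=C_3+1$ and integrate \eqref{ode} over $[p_c,p_+]$. We get
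\[
\Gamma(p_+)\geq\tfrac12M^{-C_3}\exp(cM^{\alpha/4})>1
\]
for $M$ large, a contradiction.

Finally, (c) and Lemma \ref{peierls} give $\pi_{p_-}(n)\leq C\exp(-cn/L)$. Lemma \ref{stable} and Lemma \ref{corridor}, along a straight corridor of boxes of radius $L$, give $\pi_{p_-}(n)\geq c(L)\exp(-Cn/L)$. This proves (e). \qed

\section{Proof of Corollary \ref{cor1} and Corollary \ref{cor2}}\label{corollaries}
For Corollary \ref{cor1} take $g(u)=\exp(-\zeta F^{-1}(u))$, $\e=1/\zeta$ and $g_c:=e^{-\zeta x_c}$. The quantile function $F^{-1}$ is monotone and has a positive derivative at $p_c$. So $|F^{-1}(u)-x_c|\geq c|u-p_c|$ for all $u$, and the reverse inequality holds near $p_c$ with another constant. Therefore
\[
g(p_c\pm\e)\asymp g_c,\qquad g(p_c+2^j\e)\leq g_ce^{-c2^j},\qquad g(p_c-2^j\e)\geq g_ce^{c2^j}.
\]
Hence $\cG_\e\lesssim g_c$ and $\cR_\e\lesssim1/g_c$, and Theorem \ref{teo1} gives the claim.

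For Corollary \ref{cor2} take $g(u)=(1-u/p)_+^{1/\mu}$ and $\e=(p-p_c)/2$. Only the term $j=0$ survives in the sum defining $\cG_\e$, so $\cG_\e\lesssim\e^{1/\mu}$. Moreover $\cR_\e\lesssim\e^{-1/\mu}\sum_j2^{(\kappa-1/\mu)j}\lesssim\e^{-1/\mu}$. To conclude, apply Theorem \ref{teo1} and note that $\xi_\e\asymp\xi_{2\e}$ by (a) and (e). \qed

\section{Proof of Proposition \ref{ratio}}\label{proofratio}
Here $p=p_c$, and we use only (I2) and classical facts. Put $h(r):=r\pi(r)$.

\subsection{Counting the front}
The following argument is a coarse version of one due to Hammersley (cf.\ \cite{DCT}). Partition $\Z^3$ into \emph{cells} of side $\rho$. Let $S$ be a random set with $B_\rho\subset S\subset B_m$, such that each event $\{S=S_0\}$ is determined by the edges touching $S_0$. Let $N(S)$ count the cells that contain the outer endpoint of an open edge leaving $S$. We claim that
\begin{equation}\label{front}
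\E N(S)\geq1 .
\end{equation}
Indeed, decompose a long open path at its last visit to $S$. The rest of the path uses no edge touching $S$. So $q(\rho,n)\leq\E N(S)\,q(\rho,n-m-2\rho)$ for all large $n$. If \eqref{front} failed, $\pi(n)$ would decay exponentially, which is false at $p_c$.

Take for $S$ the cluster of $B_\rho$ in $B_R$, with $R\geq10\rho$. By independence, $\E N(S)\lesssim(R/\rho)^2q(\rho,R/3)^2$. By \eqref{front} and (I2), we obtain
\begin{equation}\label{base}
h(R)\gtrsim h(\rho)\qquad(1\leq\rho\leq R).
\end{equation}
In view of \eqref{base}, it suffices to find $M$ such that $h(Mr)\geq2h(r)$ for all $r\geq1$.

Suppose then that $h(R)<2h(r)$, with $R=Mr$. We will bound $M$ by an absolute constant. By \eqref{base} and (I2),
\begin{equation}\label{marginal}
q(s,s')\lesssim s/s'\qquad(r\leq s\leq s'\leq R).
\end{equation}
Cover $B_{4s}$ by smaller boxes and use Harris' inequality. This gives an absolute constant $M_1$ such that, with $\rho:=M_1r$,
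\begin{equation}\label{holes}
\P(\text{some open path in $B_{4s}$ has diameter at least }s)\leq1-c\qquad(\rho\leq s\leq R).
\end{equation}

\subsection{Tortuosity}
The \emph{$\rho$-length} of a path is the least number of subpaths of diameter at most $\rho$ into which it can be cut.

\begin{Lemma}\label{tortuous}
For each $T>0$ and for $M$ large, with probability at least $1-C(T)e^{-c(T)M}$, every open path from $B_\rho$ to $\partial B_R$ has $\rho$-length larger than $TR/\rho$.
\end{Lemma}
\begin{proof}
We write $\|\cdot\|$ for the Euclidean norm. For a path $\gamma$, consider the ordered sequences of its vertices that start and end at its ends and whose \emph{steps} satisfy $\|x_i-x_{i-1}\|\geq s$. Let $\ell_s(\gamma)$ be the maximum of $\sum_i\|x_i-x_{i-1}\|$ over these sequences. A step longer than $3s$ can be subdivided, so some maximizer has all steps in $[s,3s]$.

Fix a small $\eta>0$. A step is \emph{straight} if the corresponding part of $\gamma$ stays within distance $\eta s$ of the segment between its ends. If a step is not straight, inserting a vertex farther than $\eta s$ from the segment increases the sum by at least $c\eta^2s$. Hence
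\[
\ell_{\eta s}(\gamma)\geq\ell_s(\gamma)+c\eta^2s\cdot\#\{\text{steps that are not straight}\}.
\]

Let $\rho\leq\eta s$ and $s\leq R/10$. Call a cube of side $s$ bad if an open straight step of length in $[s,3s]$ starts in it. Up to an error $\eta s$, there are $O(\eta^{-6})$ possible segments. Along each of them, the step realizes the event in \eqref{holes}, at scale $3\eta s$, in $c/\eta$ disjoint boxes. So a cube is bad with probability at most $C\eta^{-6}(1-c)^{c/\eta}$.

Fix $\eta$ so small that Lemma \ref{peierls} applies. Except with probability $Ce^{-cR/s}$, every open path $\gamma$ from $B_\rho$ to $\partial B_R$ then satisfies $\ell_{\eta s}(\gamma)\geq\ell_s(\gamma)+c\eta^2R$. Applying this for $s=2\eta^{-j}\rho$, $1\leq j\leq J$, gives $\ell_{2\rho}(\gamma)\geq cJ\eta^2R$.

Now cut $\gamma$ into subpaths of diameter at most $\rho$. A step of Euclidean length at least $2\rho$ contains some number $k\geq1$ of cut points in its interior, and its length is at most $4k\rho$. So $\ell_{2\rho}(\gamma)$ is at most $4\rho$ times the $\rho$-length of $\gamma$. Take $J$ large.
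\end{proof}

\subsection{Conclusion}
Let $d(y)$ be the least $\rho$-length of an open path from $B_\rho$ to $y$, with $d=0$ on $B_\rho$. Put $S_n:=\{d\leq n\}$ and $m:=\lfloor TR/\rho\rfloor$. Each $S_n$ satisfies the assumptions of \eqref{front}. Every cell counted by $N(S_n)$ contains a vertex with $d=n+1$.

For a cell $b$, let $N_b$ be the maximal number of vertex-disjoint open paths of diameter at least $\rho$ in the box of radius $4\rho$ around $b$. By \eqref{holes} and BK, $\E N_b\leq C$.

Suppose that $y\in b$ and $d(y)=n\geq2$. The last two subpaths of an optimal path to $y$ together have diameter larger than $\rho$, and $d\in[n-2,n]$ along them. Values of $n$ differing by at least $3$ thus give disjoint paths. So $d$ takes at most $3N_b+3$ finite values on $b$.

Let $b$ be at distance $t\in[30\rho,R]$ from the origin. If $d$ is finite somewhere on $b$, there is an arm from $B_\rho$ to distance $t/3$. There is also an arm from the box of radius $5\rho$ around $b$ to distance $t/3$ from $b$. These two arms and $N_b$ are independent. By \eqref{marginal}, the expected number of finite values of $d$ on $b$ is at most $C(\rho/t)^2$. The sum of this bound over the cells meeting $B_R$ is at most $CR/\rho$.

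On the event of Lemma \ref{tortuous} we have $S_m\subset B_R$. Off this event we use $N(S_n)\lesssim m^3$. Therefore, by \eqref{front},
\[
m\leq\sum_{n<m}\E N(S_n)\leq CR/\rho+C(T)\,m^4e^{-c(T)M},
\]
where $C$ does not depend on $T$. For $T=2C+2$ this fails once $M$ exceeds an absolute constant. \qed

\section{Proof of Proposition \ref{FS}}\label{proofFS}
Recall that (C), and hence Lemma \ref{corridor}, holds at all scales for $p\geq p_c$. We write $o(1)$ for quantities that tend to $0$ as $\delta_1\downarrow0$, uniformly in $p$ and $r$. Note that $r\to\infty$ as $\delta_1\downarrow0$.

\emph{Step 1: quarter faces.} Each face of $B_R(x)$ splits into four congruent \emph{quarter faces}. Fix $n$ and cover $B_r$ by $O(n^3)$ boxes $B_{R/n}(x)$. If $B_r\lr\partial B_{2r}$, one of these boxes is connected in $B_R(x)$ to a quarter face of $B_R(x)$. These increasing events all have the same probability. By Harris' inequality, each has probability $1-o(1)$.

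Let $F$ be a quarter face of $B_R(x)$, and let $\gamma\ni x$ be a connected set of diameter at least $R$. Both $\gamma$ and any path from $F$ to $B_{R/n}(x)$ cross $c\log n$ disjoint dyadic annuli around $x$. In each annulus, Lemma \ref{corridor} connects them with probability at least $c$. By \eqref{F1} with source $F$ and $A=B_{R/n}(x)$, we get $\P_p(\gamma\nlr F)\leq o(1)+Cn^{-c}$. Since $n$ is arbitrary,
\begin{equation}\label{quarter}
\P_p(\gamma\nlr F\text{ in }B_R(x))=o(1).
\end{equation}

\emph{Step 2: steering.} Let $z,z'$ be neighbouring sites. From now on all connections are in $B_{100R}(z)$. Let $\gamma$ be a path from a point $x\in B_{4R}(z)$ to $\partial B_R(x)$. Choose $x_0=x,x_1,\dots,x_l$, with $l\leq40$, with increments of the form $\pm Re_i$, and with $|x_l-z'|\leq R$. Put $A_j:=B_R(x_j)$.

For every $y\in A_j$, some quarter face of $B_R(y)$ is contained in $A_{j+1}$. By \eqref{F1} and \eqref{quarter}, $\P_p(\gamma\nlr A_{j+1})\leq\P_p(\gamma\nlr A_j)+o(1)$. Hence
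\begin{equation}\label{steer}
\P_p(\gamma\nlr B_{2R}(z'))=o(1).
\end{equation}

\emph{Step 3: the marks.} A path from $0$ to $\partial B_t$ contains a curve at $B_{t/2}$. So \eqref{F2}, Lemma \ref{corridor}, (I2) and \eqref{base} give
\begin{equation}\label{ratiop}
\pi_p(s)\gtrsim\pi_p(t)\,q(t/2,s)\gtrsim(t/s)\,\pi_p(t)\qquad(1\leq t<s).
\end{equation}
Fix a large integer $k$ and put $s:=R/k$. The marks are the points of $v\Z^3$, where $v:=\lceil s\,\pi_p(s)^{1/3}\rceil$. Since $\pi_p(s)\gtrsim1/s$, the number of marks in a box of radius $s$ is of order $1/\pi_p(s)$.

Let $X$ count the marks of a box $Q$ of radius $s$ that are connected to $\partial(3Q)$. By \eqref{ratiop}, $\E_pX\asymp1$. Two distinct marks $x,x'$ are both counted with probability at most $\pi_p(|x-x'|/3)^2\lesssim(s/|x-x'|)^2\pi_p(s)^2$. Summing over the pairs gives $\E_pX^2\lesssim1$, so $\P_p(X>0)\geq c$. By \eqref{F2} and (C), any curve at $Q$ is connected in $KQ$ to a mark of $Q$ with probability at least $c$.

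Let $T$ be the set of marks in $B_{4R}(z')$. A connected set that meets both $B_{4R}(z)$ and $B_{2R}(z')$ contains curves at $ck$ boxes of radius $s$ whose $K$-dilates are disjoint and lie in $B_{4R}(z')$. So it fails to be connected to $T$ with probability at most $e^{-ck}$. By \eqref{F1} and \eqref{steer}, every $\gamma$ as in Step 2 satisfies
\begin{equation}\label{land}
\P_p(\gamma\nlr T)\leq o(1)+e^{-ck/3}.
\end{equation}

\emph{Step 4: conclusion.} By (I1) and \eqref{land}, a mark of $B_{4R}(z)$ is active and not connected to $T$ with probability at most $\pi_p(R)\bigl(o(1)+e^{-ck/3}\bigr)^{1/3}$. There are at most $Ck^3/\pi_p(s)$ marks in $B_{4R}(z)$, and $\pi_p(R)\leq\pi_p(s)$. So the second condition of Definition \ref{defgood} fails with probability at most $Ck^3\bigl(o(1)+e^{-ck/3}\bigr)^{1/3}$.

For the first condition, apply \eqref{land} with $z$ and $z'$ exchanged. A mark of $B_{4R}(z)$ that is connected to a path in $B_{5R}(z')$ is active. So this condition fails with probability at most $o(1)+e^{-ck/3}$. To conclude, choose $k$ large and then $\delta_1$ small. \qed

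\end{document}
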